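# Trickle-Down for Hypergraph Edge Colorings: Sampling at the Pippenger–Spencer Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Pippenger–Spencer theorem says that a hypergraph with bounded edge size, maximum degree $\Delta$ and small codegrees has a proper edge coloring with $(1+\varepsilon)\Delta$ colors. We show that these colorings can be sampled almost uniformly and counted approximately in polynomial time, provided $\Delta$ is at least a large multiple of the logarithm of the number of vertices. For edges of size $k$, earlier methods need at least about $k\Delta$ colors. Our proof applies the trickle-down equation for localization schemes to a measure on partial colorings. This measure is built to satisfy the terminal condition of trickle-down at every configuration, and to reproduce the uniform distribution exactly on typical ones.

## 1 Introduction

One of the central results of the nibble method is the theorem of Pippenger and Spencer [PS89, Kah96]. Suppose that every edge of a hypergraph has at most $k$ vertices, every vertex lies in at most $\Delta$ edges, and every two vertices share $o(\Delta)$ edges. Then $(1+o(1))\Delta$ colors suffice to color the edges so that intersecting edges get different colors. A vertex of degree $\Delta$ shows that this is asymptotically optimal. Such a coloring can be found efficiently [MR00], but the construction does not tell us how to find a *uniformly random* one.

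An edge coloring is a vertex coloring of the line graph, whose degree $D$ can be as large as $k(\Delta-1)$. General methods for sampling $q$-colorings need $q>D$. For even $q<D$, approximate counting is NP-hard on general graphs [GŠV15]. Already for $k=2$ the Glauber dynamics can be reducible when $q<2\Delta$, and the question of whether any algorithm can use fewer colors is raised in [CWZZ25, DKLP25]. For hypergraphs, the gap between existence and sampling is a factor of $k$.

**Our contribution.** We close this gap for every $k$, for all hypergraphs on $n$ vertices with $\Delta\ge C\log n$. The main tool is the trickle-down equation of Anari, Koehler and Vuong [AKV24], which bounds the covariance of a measure by backward induction along a localization process. The induction must start from a bound on the fully localized measures, and for colorings in our range no such bound holds. We construct a different measure for which it does hold, and from which uniform colorings can be extracted.

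**Example application: Latin hypercubes.** Consider $k$-dimensional arrays of side $m$, filled with $q$ symbols so that no axis-parallel line repeats a symbol. Every cell constrains $k(m-1)$ other cells.

**Theorem 1.1 (Informal).** *For every $k$ there is $c>0$ such that, for large $m$ and $q\ge m+m^{1-c}$, these arrays can be sampled and approximately counted in polynomial time.*

### 1.1 Our results

Edges are nonempty and may be repeated. The *codegree* of two distinct vertices is the number of edges containing both.

**Theorem 1.2.** *For every $k\ge2$ there is a constant $C_k$ with the following property. Let $0<\varepsilon\le1/2$, and let $H$ be a hypergraph on $n\ge2$ vertices whose edges have size at most $k$ and whose degrees are at most $\Delta$. Suppose that*
$$\text{all codegrees are at most }\varepsilon^{C_k}\Delta,\qquad \Delta\ge\varepsilon^{-C_k}\log n,\qquad q\ge(1+\varepsilon)\Delta .$$
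*Then $H$ has a proper edge coloring with $q$ colors. Moreover, given $\xi\in(0,1)$, in time $\operatorname{poly}(n,q,1/\xi)$ one can:*

1. *sample such a coloring within total variation distance $\xi$ of uniform;*
2. *estimate the number of such colorings within a factor $1\pm\xi$, with probability at least $3/4$.*

We assume no regularity, girth or expansion. Since the dependence on $\varepsilon$ is polynomial, we may also take $\varepsilon=\Delta^{-1/(2C_k)}$. Call a hypergraph *linear* if its codegrees are at most one.

**Corollary 1.3.** *For every $k$ there are $c,\Delta_0>0$ such that the conclusions above hold for linear hypergraphs with edges of size at most $k$, whenever $\Delta\ge\max\{\Delta_0,\log^2n\}$ and $q\ge\Delta+\Delta^{1-c}$.*

**Remark 1.4 (Limitations).** The existence theorem needs no relation between $\Delta$ and $n$. Our proof does, because it takes a union bound over the hypergraph, so it does not cover bounded degrees. Our exponent $c$ is also smaller than the exponent $1/k$ known for existence [MR00].

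### 1.2 Our techniques

**Challenge: bad pinnings.** In a typical coloring, we expect each edge to have about $\varepsilon^k\Delta$ or more available colors. In an atypical coloring it may have only its own. Trickle-down quantifies over all pinnings, so it sees these configurations. Swapping two colors does not obviously help when $k\ge3$. Heuristically, a two-colored component branches at rate $(k-1)\Delta/q$, which exceeds one.

**Trickle-down for partial colorings.** Give each uncolored edge a weight $z$. Partial colorings form a downward closed family, and the terminal condition of trickle-down becomes a bound on the matrix of pairwise interactions between colors that can be added. Conflicts are organized into cliques, each choice lies in few of them, and cliques contribute with the favorable sign. So the condition holds once $z$ is a small multiple of $\Delta$. However, this measure does not tell us how to sample complete colorings.

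**Weighting by completions.** To correct this, we would like to weight a partial coloring by its number of completions. Typically the uncolored edges are sparse and have many available colors. The number of completions is then a smooth function of the partial coloring, and it barely affects the interaction matrix.

At atypical configurations we replace it by a smooth surrogate. Short lists are padded with a dummy color, and the correction is switched off near vertices with many uncolored edges. The switch is spread over a long range of degrees, which keeps its second derivatives small.

**Typicality from trickle-down.** It remains to show that the surrogate is rarely used. Trickle-down gives a Poincaré inequality with no assumption about typical behavior. Together with the symmetry between colors, this inequality shows that lists are long with probability $1-e^{-\Omega(\Delta)}$. Rejection sampling then gives the uniform distribution.

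### 1.3 Some example applications

**Latin hypercubes.** Take the axis-parallel lines as vertices and the cells as edges. This hypergraph is linear and $k$-uniform, with degree $m$ and $km^{k-1}$ vertices. So Corollary 1.3 gives Theorem 1.1.

**Partitions into partial Steiner systems.** Color the $k$-subsets of $[m]$ so that two sets sharing $k-1$ elements get different colors. Taking the $(k-1)$-subsets as vertices gives a linear hypergraph of degree $m-k+1$. Thus $m+m^{1-c}$ colors suffice for sampling.

**Near-resolutions of designs.** The blocks of any large Steiner system $S(2,k,m)$ form a linear hypergraph of degree $\Delta=(m-1)/(k-1)$. We can sample their ordered partitions into $\lceil\Delta+\Delta^{1-c}\rceil$ partial parallel classes.

### 1.4 Other related work

For vertex colorings of graphs of maximum degree $D$, Jerrum [Jer95] proved rapid mixing for $q>2D$. Recent work reaches $(1+1/e)D$ for general graphs [Yan26] and $(1+\varepsilon)D$ for girth at least five [CL26].

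The closest results concern line graphs of graphs. Matrix trickle-down [ALO21], which extends Oppenheim's theorem [Opp18], gives $q\ge(1+o(1))D$ [WZZ24]. Haqi [Haq26] improved this to $q\ge D+5$. For $k\ge3$, we know of no earlier sampler or approximation scheme for our class of hypergraphs with $q<D$.

The form of trickle-down that we use, Theorem 3.1, is due to Chen, Chen, Chen, Yin and Zhang [CCC+25]. They specialized the equation of [AKV24] to the negative-fields localization [CE22]. Göbel et al. [GJM+26] later gave a proof by Bochner's method.

Three other ideas have clear precedents. Adding defects to the state space and reweighting them is central to the permanent algorithm [JSV04]. Using local uniformity when the degree is $\Omega(\log n)$ goes back to Dyer and Frieze [DF03]. The switching identity in Section 6 is a version of the standard recursion for random matchings; compare [KK98].

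### 1.5 Organization

Section 2 fixes notation, and Section 3 derives the trickle-down criterion. Section 4 defines the softened measure and proves Theorem 1.2 from two properties of it. These are a Poincaré inequality, proved in Section 5, and a description of typical configurations, proved in Section 6.

## 2 Preliminaries

### 2.1 Notation

Write $H=(V,E)$, so $|E|\le n\Delta$. An *item* is a pair $(e,c)\in E\times[q]$. We identify a proper partial coloring $\tau$ with its set of items. Given $\tau$, we use the following notation.

- $U$ is the set of uncolored edges, and $d_v$ is the number of them containing $v$.
- $M_v$ is the set of colors missing at $v$. Thus $|M_v|\ge q-\Delta$.
- For $S\subseteq V$, $N_S=|\bigcap_{v\in S}M_v|$, with $N_\emptyset=q$.
- The *list* of an edge $g$ is $\bigcap_{v\in g}M_v$, and its size is $L_g=N_g$.

If $q>2kΔ$, then Theorem 1.2 follows from [Jer95]. We therefore assume $q\le2k\Delta$. Put $\theta=\varepsilon^{C_k/4}$, so that the hypotheses read
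$$\text{codegrees}\le\theta^4\Delta,\qquad \theta^4\Delta\ge\log n\ge\log2. \tag{1}$$

We write $X\lesssim Y$ if $X\le\varepsilon^{-C}Y$, where $C$ depends only on $k$ and **not on $C_k$**. We write $O_*(Y)$ for a quantity whose absolute value is $\lesssim Y$. The constant $C_k$ is chosen last. Hence any quantity that is $O_*(\theta)$ may be assumed smaller than any given power of $\varepsilon$.

We often use the Schur test: if a matrix has absolute row sums at most $A$ and absolute column sums at most $B$, then its operator norm is at most $\sqrt{AB}$.

### 2.2 Cluster expansion

For a set $S$ of nodes in a graph, let $\varphi(S)=\sum_F(-1)^{|F|}$, where $F$ ranges over the edge sets of connected graphs with node set $S$ contained in the given graph.

**Fact 2.1 ([Pen67, BCKL13]).** *The number of spanning trees on $S$ is at least $|\varphi(S)|$. In a graph of maximum degree $D$, at most $(eD)^{j-1}$ subtrees on $j$ nodes contain a given node.*

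**Fact 2.2 ([KP86]; see [FV17, Theorem 5.4]).** *Consider finitely many polymers $\gamma$, each with a nonempty support of size $|\gamma|$ and a weight $w_\gamma$. Let $Z=\sum\prod_\gamma w_\gamma$, summed over families of polymers with disjoint supports. Suppose that $\sum_{\gamma\ni g}|w_\gamma|e^{|\gamma|}\le1$ for every point $g$. Then $Z\neq0$, and $\log Z$ is an absolutely convergent power series in the weights. The terms involving a given $\gamma$ have total absolute value at most $|w_\gamma|e^{|\gamma|}$.*

## 3 Trickle-down equation for downward closed families

Let $\nu$ be a probability measure whose support is a finite downward closed family of sets. Call $i\notin S$ *addable* at $S$ if $\nu(S+i)>0$. For distinct addable $i,j$, define
$$r_S(i)=\frac{\nu(S+i)}{\nu(S)},\qquad \mathbf M_S(i,j)=\frac{\nu(S+i+j)\,\nu(S)}{\nu(S+i)\,\nu(S+j)}-1,\qquad \mathbf M_S(i,i)=-1 .$$

**Theorem 3.1 (after [CCC+25]).** *If $\mathbf M_S\preceq\frac12\operatorname{diag}(r_S)^{-1}$ for every $S$ in the support, then every function $F$ satisfies*
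$$\operatorname{Var}_\nu F\le2\,\mathcal E(F),\qquad\text{where }\ \mathcal E(F)=\mathbb E_{X\sim\nu}\sum_{i\in X}\big(F(X)-F(X-i)\big)^2 .$$

*Proof.* Draw $X\sim\nu$ and give its elements independent uniform labels in $[0,1]$. Let $S_s$ be the set of elements with label above $s$. As $s$ decreases from $1$ to $0$, the set $X$ is revealed.

Given $S_s=S$, the set $X\setminus S$ has law $\nu^S_s(T)\propto\nu(S\cup T)s^{|T|}$. Let $m_s$ and $\Sigma_s$ be the mean and covariance of its indicator vector, and let $\Pi_s=\operatorname{diag}(m_s)$. Inverses are taken on the addable coordinates.

An element $i$ is revealed at rate $m_s(i)/s$. When this happens, the conditional mean of $F$ jumps by $\operatorname{Cov}_s(F,\mathbf 1_i)/m_s(i)$. Summing the squared jumps of this martingale gives
$$\operatorname{Var}(F\mid S_s)=\int_0^s\mathbb E\Big[\sum_i\frac{\operatorname{Cov}_y(F,\mathbf 1_i)^2}{m_y(i)}\,\Big|\,S_s\Big]\frac{dy}{y}. \tag{2}$$
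For linear $F$, this is the trickle-down equation of [AKV24] for this localization:
$$\Sigma_s=\int_0^s\mathbb E\big[\Sigma_y\Pi_y^{-1}\Sigma_y\mid S_s\big]\frac{dy}{y}. \tag{3}$$

Let $h(s)\ge1$ be the least number such that $\Sigma\preceq h(s)\Pi$ for every measure $\nu_s^S$. Put $G(s)=\int_0^sh(y)^2\,dy$. Since $\mathbb E[\Pi_y\mid S_s]=(y/s)\Pi_s$, equation (3) gives $h(s)\le G(s)/s$. Thus $G'\le G^2/s^2$, which says that $1/s-1/G(s)$ is nonincreasing.

For the terminal condition, write $R=\operatorname{diag}(r_S)$ and expand $\nu_s^S$ at $s=0$:
$$\Pi^{-1/2}\Sigma\,\Pi^{-1/2}=I+sR^{1/2}\mathbf M_SR^{1/2}+O(s^2).$$
By hypothesis, $h(s)\le1+s/2+O(s^2)$. Hence $\limsup_{s\to0}(1/s-1/G(s))\le1/2$. It follows that $h(s)\le(1-s/2)^{-1}$ on $(0,1]$.

Finally, let $v(s)=\mathbb E\operatorname{Var}(F\mid S_s)$. By duality, $\Sigma_s\preceq h(s)\Pi_s$ implies
$$\sum_i\operatorname{Cov}_s(F,\mathbf 1_i)^2/m_s(i)\le h(s)\operatorname{Var}_sF.$$
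So (2) gives $v'\le hv/s$. Also $v(s)=s\,\mathcal E(F)+O(s^2)$. Therefore
$$v(1)\le\mathcal E(F)\exp\int_0^1\frac{h(s)-1}{s}\,ds\le2\,\mathcal E(F).\qquad\square$$

## 4 Sampling and counting via a softened measure

### 4.1 The softened measure

Set
$$x_0=\tfrac12(\varepsilon/3)^k,\qquad \Psi=1+\log\frac1{x_0},\qquad \eta=\frac1{100k\Psi},\qquad z=\theta\Delta,\qquad b_0=\frac{4e^{2\Psi+2}z}{x_0}.$$

**Padding.** Let $\psi(L)=\log(L/q)$ for $L\ge x_0q$, and continue $\psi$ along its tangent line for $L<x_0q$. On $[0,q]$ we have $-\Psi\le\psi\le0$ and $\psi(L)\ge\log(L/q)$. Also $|\psi'|\lesssim\Delta^{-1}$, and $\psi'$ has Lipschitz constant $\lesssim\Delta^{-2}$.

**Cutoff.** Fix a $C^2$ function $\chi_0:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Let $\Lambda$ be a large absolute constant times $1/\eta$. Put
$$\chi(x)=\chi_0\big(\log(x/b_0)/\Lambda\big),\qquad b=e^\Lambda b_0+2.$$
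Then $\chi=1$ on $[0,b_0]$ and $\chi=0$ on $[b-2,\infty)$, and
$$|\chi'(x)|\le\frac{\eta}{3+x},\qquad|\chi''(x)|\le\frac{\eta}{(3+x)^2},\qquad b\lesssim\theta\Delta. \tag{4}$$
The last bound holds because $\Lambda=O_k(\log(1/\varepsilon))$.

**Hidden colors.** For a partial coloring $\tau$ and an edge $g$, define
$$a_g=\mathbf 1[g\in U]\prod_{v\in g}\chi(d_v),\qquad P_g(c)=\mathbf 1[c\text{ is in the list of }g]\cdot\frac{a_g\,e^{-a_g\psi(L_g)}}{q}.$$
We have $\sum_cP_g(c)\le1$ and $P_g(c)\le\rho:=e^\Psi/q$. Assign the remaining mass of $P_g$ to a dummy color $*$.

An assignment $\zeta\in([q]\cup\{*\})^U$ is *proper* if no two intersecting edges get the same color from $[q]$. The softened measure is
$$\pi(\tau,\zeta)\propto z^{|U|}\prod_{g\in U}e^{a_g\psi(L_g)}P_g(\zeta_g)\cdot\mathbf 1[\zeta\text{ is proper}].$$
Let $Y$ be the probability that independent draws from the laws $P_g$ form a proper assignment. Lemma 5.3 shows that $Y>0$. The marginal law of $\tau$ is
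$$\pi(\tau)\propto z^{|U|}e^{\Phi(\tau)},\qquad \Phi=\sum_ga_g\psi(L_g)+\log Y. \tag{5}$$
It is supported on all proper partial colorings and is invariant under permutations of the colors.

Let $\mathcal G$ be the event that $d_v\le b_0$ for all $v$ and that $\zeta$ does not use $*$.

**Proposition 4.1.** *Conditional on $\mathcal G$, the coloring $\tau\cup\zeta$ is a uniformly random proper edge coloring of $H$.*

*Proof.* On $\mathcal G$ we have $a_g=1$ for all $g\in U$. So the weight of $(\tau,\zeta)$ is $(z/q)^{|U|}$ if $\tau\cup\zeta$ is a proper coloring, and zero otherwise. Each proper coloring arises once for each set $U$ of maximum degree at most $b_0$. The total weight of these sets does not depend on the coloring. $\square$

### 4.2 Proof of Theorem 1.2

We use Theorem 5.1, Lemma 5.2(a) and Theorem 6.1, which are proved in the next two sections. Theorem 6.1 gives $\pi(\mathcal G)\ge3/4$, so in particular a proper coloring exists. Real numbers are computed to inverse polynomial precision.

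**Sampling $\zeta$ and estimating $Y$.** Fix $\tau$. An edge with $a_g>0$ meets at most $kb$ uncolored edges, and every other uncolored edge has $\zeta_g=*$.

Given the other hidden colors, $\zeta_g$ has law $P_g$ conditioned to avoid at most $kb$ colors. Changing one neighbor moves this law by at most $4\rho$ in total variation. Since $4\rho kb\lesssim\theta$, path coupling [BD97] shows that heat-bath updates mix in $O(|E|\log(|E|/\xi))$ steps. The same holds for any subset of $U$.

Now add the edges of $U$ one at a time. This writes $Y$ as a product of probabilities that a new independent draw avoids a conflict. Each factor is at least $1-kb\rho\ge1/2$ and can be estimated by sampling. So we can estimate $Y$, and hence any ratio $r_\tau(i)=\pi(\tau+i)/\pi(\tau)$, to inverse polynomial relative error with high probability.

**Sampling $\tau$.** By Lemma 5.2(a) and (1), all ratios $r_\tau(i)$ are at most $1$. Consider the lazy version of the following chain:

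1. Choose an item $i$ uniformly from $E\times[q]$.
2. If $i\in\tau$, remove it. If $i$ is addable, add it with probability $r_\tau(i)$.

This chain is reversible for (5). By Theorem 5.1, its spectral gap is at least $1/(4q|E|)$. The empty coloring has maximum weight, so $\pi(\emptyset)\ge(q+1)^{-|E|}$. Hence the chain mixes in polynomial time from $\emptyset$. With sufficiently accurate estimates of the ratios, the simulated chain can be coupled to the exact one throughout the run, up to any inverse polynomial failure probability.

**Sampling a coloring.** Draw $(\tau,\zeta)$, and output $\tau\cup\zeta$ if $\mathcal G$ holds. Otherwise repeat, for at most $O(\log(2/\xi))$ rounds. Proposition 4.1 gives part 1.

**Counting.** Let $H_j$ consist of the first $j$ edges $e_1,\dots,e_j$ of $H$, on the same vertex set, and let $Z_j$ be its number of colorings. Each $H_j$ satisfies the hypotheses of the theorem, and $Z_0=1$.

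The ratio $Z_j/Z_{j-1}$ is the expected number of colors available to $e_j$ in a uniform coloring of $H_{j-1}$. Under the softened measure for $H_{j-1}$, Theorem 6.1 shows that $\mathcal G\cap\{N_{e_j}\ge x_0q\}$ has probability at least $1/2$. On this event, at least $x_0q-kb_0\ge x_0q/2$ colors are available in $\tau\cup\zeta$.

So each ratio is the mean of a variable in $[0,q]$ and is at least $x_0q/4\ge1$. Polynomially many samples estimate every ratio to relative error $\xi/(4|E|)$. Multiplying the estimates gives part 2. $\square$

## 5 Poincaré inequality for the softened measure

From now on $\pi$ usually denotes the marginal (5). We include a small tilt, which will give tail bounds in Section 6.

**Theorem 5.1.** *Let $S\subseteq V$ have size at most $k$, let $0\le s\le\theta^2$, and let $\pi_s\propto\pi\,e^{-sN_S}$. Then every $F$ satisfies*
$$\operatorname{Var}_{\pi_s}F\le2\,\mathbb E_{\pi_s}\sum_{i\in\tau}\big(F(\tau)-F(\tau-i)\big)^2 .$$

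We first state the estimates on $\Phi$ that we need and deduce the theorem from them. Their proofs follow.

### 5.1 Bounding the interaction matrix

The function $\Phi$ depends only on the *state* $(U,(M_v)_{v\in V})$, and its formula makes sense for arbitrary states. Define two families of commuting shift operators on functions of the state:

- $T_e$ deletes $e$ from $U$;
- $T_{ec}$ deletes $c$ from $M_v$ for every $v\in e$.

Write $\partial_e=T_e-1$ and $\partial_{ec}=T_{ec}-1$. Adding the item $(e,c)$ corresponds to the difference operator $T_eT_{ec}-1=\partial_e+T_e\partial_{ec}$.

Fix $\tau$. For addable items $i=(e,c)$ and $j=(f,c')$ with $e\ne f$, the mixed difference of $\Phi$ at $\tau$ is
$$\kappa_{ij}=\kappa^0(e,f)+\kappa^1(i,f)+\kappa^1(j,e)+\kappa^2(i,j),$$
where
$$\kappa^0(e,f)=\partial_e\partial_f\Phi,\qquad\kappa^1(i,f)=T_e\partial_{ec}\partial_f\Phi,\qquad\kappa^2(i,j)=T_eT_f\partial_{ec}\partial_{fc'}\Phi .$$
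Both $\kappa^0$ and $\kappa^2$ are symmetric. Also define $w_e=\mathbf 1[e\in U]\,z^{-1}e^{\partial_e\Phi(\tau)}$.

**Lemma 5.2.** *The following hold for every $\tau$.*

- *(a) For every addable $(e,c)$, we have $r_\tau(e,c)=(1+O_*(\theta))w_e$ and $e^{-2\Psi-2}\le z\,r_\tau(e,c)\le e^{2\Psi+2}$. Also $w_e\lesssim1/z$ for every $e$.*
- *(b) $\sum_{f\ne e}|\kappa^0(e,f)|\le0.05$.*
- *(c) $|\kappa^1((e,c),f)|\le B(e,f)$ for a nonnegative matrix $B$ whose row and column sums are $\lesssim\theta$.*
- *(d) $|\kappa^2(i,j)|\lesssim\theta$ and $\sum_j|\kappa^2(i,j)|\lesssim\theta^2\Delta$.*

*Proof of Theorem 5.1.* First take $s=0$. Let $x$ be a vector indexed by the addable items, and put $\bar x_e=\sum_cx_{(e,c)}$. We show that
$$x^\top\mathbf M_\tau x\lesssim\theta^2\Delta\,\|x\|^2. \tag{6}$$
Since $1/r_\tau(i)\ge e^{-2\Psi-2}\theta\Delta$, this gives the hypothesis of Theorem 3.1.

Entries of $\mathbf M_\tau$ indexed by two items on the same edge, including diagonal entries, equal $-1$. Together they contribute $-\|\bar x\|^2$.

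For $e\ne f$, say that $i$ and $j$ *clash* if $c=c'$ and $e\cap f\ne\emptyset$. Then
$$\mathbf M_\tau(i,j)=-\mathbf 1[\text{clash}]+(e^{\kappa_{ij}}-1)-\mathbf 1[\text{clash}]\,(e^{\kappa_{ij}}-1).$$
We bound the three terms in turn.

*First term.* Write $\mathbf 1[e\cap f\ne\emptyset]=|e\cap f|-(|e\cap f|-1)_+$. For each color $c$,
$$-\sum_{e\ne f}|e\cap f|\,x_{(e,c)}x_{(f,c)}=-\sum_v\Big(\sum_{e\ni v}x_{(e,c)}\Big)^2+\sum_e|e|\,x_{(e,c)}^2\le k\sum_ex_{(e,c)}^2 .$$
The codegree bound gives $\sum_{f\ne e}(|e\cap f|-1)_+\le k^2\theta^4\Delta$. So the first term contributes at most $(k+k^2\theta^4\Delta)\|x\|^2$. By (1), this is $\lesssim\theta^2\Delta\|x\|^2$.

*Second term.* All four parts of $\kappa_{ij}$ are small, so we can expand
$$e^{\kappa_{ij}}-1=(e^{\kappa^0}-1)+e^{\kappa^0}(e^{\kappa^1(i,f)}-1)+e^{\kappa^0}(e^{\kappa^1(j,e)}-1)+R_{ij}.$$
Here $R$ is symmetric and $|R_{ij}|\lesssim B(e,f)B(f,e)+|\kappa^2(i,j)|$.

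- The first summand depends only on $e$ and $f$. By (b), it contributes at most $0.1\|\bar x\|^2$.
- Each of the next two summands gives a bilinear form in $x$ and $\bar x$. By (c), its matrix has row sums $\lesssim\theta$ and column sums $\lesssim\theta q$, so its norm is $\lesssim\theta\sqrt\Delta$. Together they contribute at most $\frac12\|\bar x\|^2+O_*(\theta^2\Delta)\|x\|^2$.
- By (c) and (d), $R$ has absolute row sums $\lesssim q\theta^2+\theta^2\Delta\lesssim\theta^2\Delta$.

*Third term.* For a given $i$, each edge $f$ carries at most one clashing item. By (b), (c) and (d), the absolute row sums are $\lesssim1+\theta^2\Delta\lesssim\theta^2\Delta$.

The total coefficient of $\|\bar x\|^2$ is $-1+0.1+0.5<0$. This proves (6).

Now let $s\le\theta^2$. The tilt changes each $r_\tau(i)$ by a factor of at most $e^s$. It changes $\mathbf M_\tau(i,j)$ only when $i$ and $j$ are compatible items of the same color whose edges both meet $S$. In that case it can multiply $1+\mathbf M_\tau(i,j)\le2$ by $e^{-s}$. The change therefore has absolute row sums at most $2sk\Delta\lesssim\theta^2\Delta$, and (6) still holds. $\square$

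### 5.2 Estimates for the hidden colors

Fix $\tau$. Call $g\in U$ *light* if $d_v\le b$ for all $v\in g$. In any state obtained by deleting at most two edges from $U$, only light edges can have $a_g\ne0$.

A light edge meets at most $kb$ uncolored edges, and any edge meets at most $kb$ light edges. We regard $Y$ as a polynomial in the variables $P_g(c)$, where $g$ is light and $c\in[q]$.

**Lemma 5.3.** *Whenever all variables lie in $[0,\rho]$, we have $Y>0$ and*
$$\Big|\frac{\partial\log Y}{\partial P_g(c)}\Big|\lesssim\theta,\qquad\Big|\frac{\partial^2\log Y}{\partial P_g(c)\,\partial P_{g'}(c')}\Big|\le\mathbf D\big((g,c),(g',c')\big).$$
*The matrix $\mathbf D$ is symmetric, does not depend on $P$, is invariant under permutations of the colors, and has row sums $\lesssim\theta\Delta$.*

*Proof.* Apply inclusion–exclusion to the conflicts, and group them into connected components. This expresses $Y$ as a polymer partition function on the intersection graph of the light edges.

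A polymer is a pair $(S,c)$, where $S$ is a connected set of at least two light edges and $c\in[q]$. Its support is $S$ and its weight is $\varphi(S)\prod_{g\in S}P_g(c)$. Set every variable to $2\rho$. By Fact 2.1,
$$\sum_{(S,c):\,g\in S}|\varphi(S)|(2\rho)^{|S|}e^{|S|}\le q\sum_{j\ge2}(ekb)^{j-1}(2e\rho)^j\lesssim qb\rho^2\lesssim\theta .$$
So Fact 2.2 applies. It gives $Y>0$ and an expansion $\log Y=\sum_{\mathbf m}t_{\mathbf m}P^{\mathbf m}$ in which, for each $g$,
$$\sum_{\mathbf m\text{ involving }g}|t_{\mathbf m}|(2\rho)^{|\mathbf m|}\lesssim\theta. \tag{7}$$

On $[0,\rho]$, the derivatives of $\log Y$ are dominated by those of $\sum|t_{\mathbf m}|P^{\mathbf m}$ at $P\equiv\rho$. Let $\mathbf D$ be the Hessian of this majorant at that point. The first derivative of the majorant in $(g,c)$, and the corresponding row sum of $\mathbf D$, are at most
$$\rho^{-1}\sum_{\mathbf m}|t_{\mathbf m}|\,\mathbf m_{g,c}\,\rho^{|\mathbf m|}\qquad\text{and}\qquad\rho^{-2}\sum_{\mathbf m}|t_{\mathbf m}|\,\mathbf m_{g,c}\,|\mathbf m|\,\rho^{|\mathbf m|},$$
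respectively. By color symmetry, neither expression depends on $c$. Average over $c$, and use (7) together with $|\mathbf m|^2\le2^{|\mathbf m|+1}$. The resulting bounds are $O_*(\theta/(q\rho))=O_*(\theta)$ and $O_*(\theta/(q\rho^2))=O_*(\theta\Delta)$. $\square$

### 5.3 Proof of Lemma 5.2

Below, $g$ is a light edge and $e\ne f$ are uncolored edges. The degrees $d_v$ are those of $\tau$. Each bound holds at every state that occurs in the differences of Section 5.1. Define
$$\alpha_{ge}=\begin{cases}1&g=e,\\ \sum_{v\in g\cap e}\frac{\eta}{1+d_v}&g\ne e,\end{cases}\qquad\beta_{ge}=\mathbf 1[g\cap e\ne\emptyset],$$
$$\sigma_{gef}=\alpha_{ge}\alpha_{gf}+\sum_{v\in g\cap e\cap f}\frac{\eta}{(1+d_v)^2}.$$
The matrix $\alpha$ has row and column sums at most $1+k\eta$. The matrix $\beta$ has row and column sums at most $kb\lesssim\theta\Delta$. For each $e$,
$$\sum_g\sum_{f\ne e}\sigma_{gef}\le(1+k\eta)^2-1+k\eta\le4k\eta. \tag{8}$$

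**Differences of the local factors.** By (4) and the product rule, $|\partial_ea_g|\le\alpha_{ge}$ and $|\partial_e\partial_fa_g|\le\sigma_{gef}$.

The operator $T_{ec}$ leaves $a_g$ unchanged and lowers $L_g$ by at most $\beta_{ge}$. The effects of $T_{ec}$ and $T_{fc'}$ on $L_g$ add, unless $c=c'$.

Let $\omega_g$ denote either $a_g\psi(L_g)$ or $a_ge^{-a_g\psi(L_g)}$. Its derivatives of total order at most two satisfy $|\partial_a^i\partial_L^j\omega_g|\lesssim\Delta^{-j}$ almost everywhere. Hence
$$|\partial_e\omega_g|\lesssim\alpha_{ge},\qquad|\partial_{ec}\omega_g|\lesssim\beta_{ge}/\Delta,$$
and
$$\begin{aligned}|\partial_e\partial_f\omega_g|&\lesssim\sigma_{gef},\\ |\partial_{ec}\partial_f\omega_g|&\lesssim\beta_{ge}\alpha_{gf}/\Delta,\\ |\partial_{ec}\partial_{fc'}\omega_g|&\lesssim\beta_{ge}\beta_{gf}\big(\mathbf 1[c=c']/\Delta+1/\Delta^2\big).\end{aligned} \tag{9}$$

**Differences of $P$.** Each $P_g(y)$ equals $\omega_g/q$, for the second choice of $\omega_g$, times the indicator that $y$ is in the list of $g$. This indicator is affected by $T_{ec}$ only when $y=c$ and $\beta_{ge}=1$. Therefore
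$$|\partial_eP_g(y)|\lesssim u_e(g,y):=\frac{\alpha_{ge}}{\Delta},\qquad|\partial_{ec}P_g(y)|\lesssim u_{ec}(g,y):=\beta_{ge}\Big(\frac{\mathbf 1[y=c]}{\Delta}+\frac1{\Delta^2}\Big).$$

The three bounds in (9) also hold for the corresponding second differences of $P_g$, measured in $\ell_1$ over $y$. For colors $y$ that are not being deleted, this is (9) divided by $q$. A deleted color contributes $O_*(\beta_{ge}\alpha_{gf}/\Delta)$ to the second line. In the third line it contributes $O_*(\beta_{ge}\beta_{gf}/\Delta)$ if $c=c'$, and $O_*(\beta_{ge}\beta_{gf}/\Delta^2)$ otherwise.

The vectors just defined satisfy
$$\|u_e\|_1\lesssim1,\qquad\|u_{ec}\|_1\lesssim\theta,\qquad\|u_{ec}\|_\infty\lesssim\frac1\Delta,\qquad\Big\|\sum_eu_e\Big\|_\infty\lesssim\frac1\Delta,\qquad\Big\|\sum_{e,c}u_{ec}\Big\|_\infty\lesssim\theta. \tag{10}$$

**Differences of $\log Y$.** Let $\partial,\partial'$ be two of our difference operators, with associated vectors $u,u'$. Interpolate $P$ bilinearly between its four values. The interpolation stays in $[0,\rho]$, so Lemma 5.3 gives
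$$|\partial\log Y|\lesssim\theta\|u\|_1,\qquad|\partial\partial'\log Y|\lesssim\theta\,\|\partial\partial'P\|_1+\langle u,\mathbf Du'\rangle. \tag{11}$$
We repeatedly use the bound $\langle u,\mathbf Du'\rangle\lesssim\theta\Delta\,\|u\|_1\|u'\|_\infty$.

**Part (a).** We have $|\partial_e\Phi|\le(1+k\eta)\Psi+O_*(\theta)\le2\Psi+1$. Also $|\partial_{ec}\Phi|\lesssim kb/\Delta+\theta^2\lesssim\theta$. Both statements now follow from (5).

**Part (b).** The sum $\sum_ga_g\psi(L_g)$ contributes at most $4k\eta\Psi=0.04$, by (8). By (8), (10) and (11), $\log Y$ contributes $O_*(\theta+\theta\Delta\cdot\Delta^{-1})=O_*(\theta)$.

**Part (c).** By (9) and (11),
$$|\kappa^1((e,c),f)|\lesssim\frac1\Delta\sum_g\beta_{ge}\alpha_{gf}+\langle u_{ec},\mathbf Du_f\rangle .$$
The right side does not depend on $c$, by the color symmetry of $\mathbf D$. Its first term has row and column sums $\lesssim\theta$. For its second term, (10) gives
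$$\sum_f\langle u_{ec},\mathbf Du_f\rangle\lesssim\theta^2,\qquad\sum_e\langle u_{ec},\mathbf Du_f\rangle=\frac1q\sum_{e,y}\langle u_{ey},\mathbf Du_f\rangle\lesssim\theta^2 .$$

**Part (d).** In the same way,
$$|\kappa^2(i,j)|\lesssim\sum_g\beta_{ge}\beta_{gf}\Big(\frac{\mathbf 1[c=c']}{\Delta}+\frac1{\Delta^2}\Big)+\langle u_{ec},\mathbf Du_{fc'}\rangle .$$
The two terms are $O_*(\theta)$ and $O_*(\theta^2)$. Their sums over $(f,c')$ are $O_*(b^2/\Delta)$ and $O_*(\theta^3\Delta)$, and both are $O_*(\theta^2\Delta)$. $\square$

## 6 Typical partial colorings

**Theorem 6.1.** *For every set $S$ of at most $k$ vertices and every vertex $v$,*
$$\pi(N_S<x_0q)\le e^{-\theta^3\Delta},\qquad\pi(d_v>b_0)\le3\Delta^2e^{-\theta^3\Delta}.$$
*Consequently, $\pi(\mathcal G)\ge3/4$.*

*Proof.* **Lists.** Write $n_S=\mathbb E_\pi N_S$. Lemma 6.2 below shows that $n_S\ge2x_0q$.

Removing an item changes $N_S$ by at most one, and only the at most $k\Delta$ items whose edges meet $S$ can change it. So Theorem 5.1 gives $\operatorname{Var}_{\pi_s}N_S\le2k\Delta$ for $0\le s\le\theta^2$. This variance is the second derivative of $\log\mathbb E_\pi e^{-s(N_S-n_S)}$. Integrating twice and applying Markov's inequality at $s=\theta^2$ gives
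$$\pi(N_S<x_0q)\le\exp(-\theta^2x_0q+k\theta^4\Delta)\le e^{-\theta^3\Delta}.$$

**Degrees.** Let $p_j=\pi(d_v=j)$. Let $p'\le\Delta e^{-\theta^3\Delta}$ be the probability that some edge at $v$ has a list shorter than $x_0q$.

If $d_v=j$ and no such edge exists, there are at least $jx_0q$ ways to color one more edge at $v$. By Lemma 5.2(a), each multiplies the weight by at least $e^{-2\Psi-2}/z$. Each resulting partial coloring arises in at most $\Delta$ ways. Hence
$$p_j\le p'+\frac{\Delta z\,e^{2\Psi+2}}{jx_0q}\,p_{j-1}\le p'+\frac{b_0}{4j}\,p_{j-1}.$$
For $j\ge b_0/2$ the last coefficient is at most $1/2$. Iterating gives $p_j\le2^{-(j-b_0/2)}+2p'$. Summing over $b_0<j\le\Delta$, and using $b_0\ge8\theta\Delta$, proves the second bound.

**The event $\mathcal G$.** If all $d_v\le b_0$ and all $L_g\ge x_0q$, then $P_g(*)=0$ for every $g\in U$. A union bound and (1) therefore give
$$\pi(\mathcal G^c)\le4n\Delta^2e^{-\theta^3\Delta}\le4\Delta^2e^{-\theta^3\Delta/2}\le\tfrac14.\qquad\square$$

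It remains to bound the mean list size. This is where the symmetry between colors gives a lower bound on the number of missing colors.

**Lemma 6.2.** *If $|S|\le k$, then $n_S\ge(\varepsilon/3)^{|S|}q$.*

*Proof.* We use induction on $|S|$, starting from $n_\emptyset=q$. Fix $v\in S$, and let $S'=S\setminus\{v\}$.

**Approximate independence.** Let $I_A$ be the indicator that color $1$ is missing at every vertex of $A$. By symmetry, $n_A=q\,\mathbb EI_A$.

Consider $F=\sum_{e\ni v}y_eI_{e\setminus v}$ for real coefficients $y_e$. Only removing an item of color $1$ can change $F$. Each edge of color $1$ meets $e\setminus v$ for at most $k\theta^4\Delta$ edges $e\ni v$. Each set $e\setminus v$ meets at most $k$ edges of color $1$, since those edges are disjoint. Theorem 5.1 and Cauchy–Schwarz give
$$\operatorname{Var}F\le2k^2\theta^4\Delta\,\|y\|^2.$$
By duality, $\sum_{e\ni v}\operatorname{Cov}(I_S,I_{e\setminus v})^2\le2k^2\theta^4\Delta$. Since $I_SI_{e\setminus v}=I_{S\cup e}$, it follows that
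$$\sum_{e\ni v}\Big|n_{S\cup e}-\frac{n_S\,n_{e\setminus v}}{q}\Big|\lesssim\theta^2\Delta^2 .$$

Theorem 5.1 also gives $\operatorname{Var}N_{S\cup e}\le4k\Delta$. By (1), $\Delta^{3/2}\lesssim\theta^2\Delta^2$. Therefore
$$\sum_{e\ni v}\mathbb E\Big|N_{S\cup e}-\frac{n_S\,n_{e\setminus v}}{q}\Big|\lesssim\theta^2\Delta^2 .$$
Put $W=\sum_{e\ni v}\mathbb E[w_e]\,n_{e\setminus v}/q$, which does not depend on $S$. Since $w_e\lesssim1/(\theta\Delta)$, we obtain
$$\mathbb E\sum_{e\ni v}w_eN_{S\cup e}=Wn_S+O_*(\theta q). \tag{12}$$
The same identity holds with $\{v\}$ in place of $S$.

**Switching.** The quantity $N_{S'}-N_S$ counts the items $(e,c)\in\tau$ for which $v\in e$ and $c$ is missing on $S'$. Removing such an item gives a partial coloring $\tau'$ in which $e$ is uncolored and $c$ is missing on $S\cup e$.

The map $(\tau,e,c)\mapsto(\tau',e,c)$ is injective. When $S=\{v\}$, it is a bijection onto all such triples. By Lemma 5.2(a), $\pi(\tau)=(1+O_*(\theta))\,w_e(\tau')\,\pi(\tau')$. Combining this with (12) gives
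$$n_{S'}-n_S\le(1+O_*(\theta))\,Wn_S+O_*(\theta q),$$
$$q-n_{\{v\}}=(1+O_*(\theta))\,Wn_{\{v\}}+O_*(\theta q).$$

We have $n_{\{v\}}\ge q-\Delta\ge2\varepsilon q/3$. So the second relation yields $1+W\le(1+O_*(\theta))\cdot3/(2\varepsilon)$. Substituting this into the first relation gives
$$n_{S'}\le\frac2\varepsilon\,n_S+O_*(\theta q).$$
By the induction hypothesis, the error term is at most $n_{S'}/3$. Hence $n_S\ge(\varepsilon/3)\,n_{S'}$. $\square$

## References

- [AKV24] N. Anari, F. Koehler, T.-D. Vuong. Trickle-down in localization schemes and applications. STOC 2024.
- [ALO21] D. Abdolazimi, K. Liu, S. Oveis Gharan. A matrix trickle-down theorem on simplicial complexes and applications to sampling colorings. FOCS 2021.
- [BCKL13] C. Borgs, J. Chayes, J. Kahn, L. Lovász. Left and right convergence of graphs with bounded degree. *Random Structures & Algorithms*, 2013.
- [BD97] R. Bubley, M. Dyer. Path coupling: a technique for proving rapid mixing in Markov chains. FOCS 1997.
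- [CCC+25] X. Chen, Z. Chen, Z. Chen, Y. Yin, X. Zhang. Rapid mixing on random regular graphs beyond uniqueness. arXiv:2504.03406.
- [CE22] Y. Chen, R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. FOCS 2022.
- [CL26] X. Chen, K. Liu. A spectral local-to-global principle for spin systems on graphs with girth at least five. arXiv:2608.25491.
- [CWZZ25] Z. Chen, Y. Wang, C. Zhang, Z. Zhang. Decay of correlation for edge colorings when $q>3\Delta$. ICALP 2025.
- [DF03] M. Dyer, A. Frieze. Randomly coloring graphs with lower bounds on girth and maximum degree. *Random Structures & Algorithms*, 2003.
- [DKLP25] L. De Meyer, F. Kardoš, A. Lagoutte, G. Perarnau. An algorithmic Vizing's theorem: toward efficient edge-coloring sampling with an optimal number of colors. arXiv:2501.11541.
- [FV17] S. Friedli, Y. Velenik. *Statistical Mechanics of Lattice Systems*. Cambridge University Press, 2017.
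- [GJM+26] A. Göbel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins, L. Schiller. A simple proof of rapid mixing on random regular graphs beyond uniqueness. arXiv:2606.27545.
- [GŠV15] A. Galanis, D. Štefankovič, E. Vigoda. Inapproximability for antiferromagnetic spin systems in the tree nonuniqueness region. *J. ACM*, 2015.
- [Haq26] A. Haqi. Sampling line-graph colorings with constant extra colors. arXiv:2609.27440.
- [Jer95] M. Jerrum. A very simple algorithm for estimating the number of $k$-colorings of a low-degree graph. *Random Structures & Algorithms*, 1995.
- [JSV04] M. Jerrum, A. Sinclair, E. Vigoda. A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries. *J. ACM*, 2004.
- [Kah96] J. Kahn. Asymptotically good list-colorings. *J. Combin. Theory Ser. A*, 1996.
- [KK98] J. Kahn, J. H. Kim. Random matchings in regular graphs. *Combinatorica*, 1998.
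- [KP86] R. Kotecký, D. Preiss. Cluster expansion for abstract polymer models. *Comm. Math. Phys.*, 1986.
- [MR00] M. Molloy, B. Reed. Near-optimal list colorings. *Random Structures & Algorithms*, 2000.
- [Opp18] I. Oppenheim. Local spectral expansion approach to high dimensional expanders, part I. *Discrete Comput. Geom.*, 2018.
- [Pen67] O. Penrose. Convergence of fugacity expansions for classical systems. In *Statistical Mechanics: Foundations and Applications*, 1967.
- [PS89] N. Pippenger, J. Spencer. Asymptotic behavior of the chromatic index for hypergraphs. *J. Combin. Theory Ser. A*, 1989.
- [WZZ24] Y. Wang, C. Zhang, Z. Zhang. Sampling proper colorings on line graphs using $(1+o(1))\Delta$ colors. STOC 2024.
- [Yan26] X. Yang. Glauber dynamics for sampling colorings: rapid mixing above $(1+1/e)\Delta$ via hidden hard-core models. arXiv:2611.04699.
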